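\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\ntr}{\mathrm{tr}\,}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sR}{\mathsf R}
\newcommand{\sC}{\mathsf C}

\title{Single ring theorem for random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

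\begin{document}

\begin{abstract}
Let $M$ be a bounded deterministic $N$ by $N$ matrix and let $P$ be a uniformly random permutation matrix. Suppose that the resolvents of $M^*M$ and $MM^*$ have nearly constant diagonals, as is the case whenever $M$ commutes with a transitive permutation group. We prove that the eigenvalues of $PM$ obey the single ring law, just as if $P$ were Haar distributed on $U(N)$. No condition of sparsity, density, integrality or invertibility is imposed on $M$. In the bulk, off an explicit small set, the law holds on every scale much larger than $(\log N/N)^{1/2}$, and the smallest singular value of $PM-w$ is at least of order $1/N$.
\end{abstract}
\maketitle

\section{Introduction and main result}

Let $M\equiv M_N$ be a deterministic complex $N\times N$ matrix, and let $P$ be uniformly distributed on the $N\times N$ permutation matrices. We study the spectrum of
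\begin{equation}
X:=PM,
\end{equation}
the matrix obtained by shuffling the rows of $M$. Let $\mu_X$ be the empirical distribution of the eigenvalues $\lambda_1(X),\dots,\lambda_N(X)$, and let $\mu_\Sigma$ be that of the singular values of $M$.

\begin{assumption}\label{ass1}
There is a constant $S_+$ with $\|M\|\le S_+$, and $\mu_\Sigma$ converges weakly to a measure $\mu_\sigma$ that is not a point mass.
\end{assumption}

Put $r_-:=(\int x^{-2}\dd\mu_\sigma)^{-1/2}$, $r_+:=(\int x^2\dd\mu_\sigma)^{1/2}$ and $\cR_\sigma:=\{r_-<|w|<r_+\}$. For $w\ne0$ set
\begin{equation}\label{pot}
u_\sigma(w):=\frac12\sup_{\omega>0}\Big(\int\log(x^2+\omega^2)\,\dd\mu_\sigma(x)+\log\frac{|w|^2}{|w|^2+\omega^2}\Big).
\end{equation}
This is the logarithmic potential of the \emph{single ring law} $\rho_\sigma$ of Haagerup and Larsen \cite{HL,HS}. We define $u_\Sigma$ and $\rho_\Sigma$ in the same way from $\mu_\Sigma$, and we write $\omega(|w|)$ for the maximizer in the definition of $u_\Sigma(w)$.

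The single ring theorem \cite{GKZ,RV,BES,HZ} states that the eigenvalue distribution of $UM$ converges to $\rho_\sigma$ if $U$ is Haar distributed on $U(N)$ or $O(N)$. Its proofs use the continuous symmetry of Haar measure, above all to bound the smallest singular value. We show that the discrete randomness of $P$ is enough. Some hypothesis on $M$ is needed: for a generic diagonal $M$, the eigenvalues of $PM$ concentrate on one circle.

\begin{assumption}\label{ass2}
For every compact $I\subset(0,\infty)$ and all large $N$,
\begin{equation}\label{hom}
\sum_{k=1}^N|G_{kk}-\ntr G|^2\le N^{1/4}
\end{equation}
holds for $G=(M^*M+\omega^2)^{-1}$ and $G=(MM^*+\omega^2)^{-1}$, for all $\omega\in I$.
\end{assumption}

\subsection{Single ring law for permutations}

\begin{thm}\label{global}
Under Assumptions \ref{ass1} and \ref{ass2}, $\mu_X$ converges weakly in probability to $\rho_\sigma$.
\end{thm}

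For the local statements, let $w_M:=N^{-1}\sum_{i,j}M_{ij}$. Given $\tau>0$, let $\cA^\tau$ be the set of $w$ with $r_-+\tau\le|w|\le r_+-\tau$ and
\begin{equation}\label{adm}
|w-w_M|\ge\tau,\qquad \frac1N\sum_{i,j}\Big(\Im\big[\bar wM(M^*M+\omega(|w|)^2)^{-1}\big]_{ij}\Big)^2\ge\tau .
\end{equation}
For real $M$, the second condition removes a neighborhood of the real axis. In general, $\cA^\tau$ fills the ring up to a set whose area vanishes with $\tau$; see \eqref{area}.

\begin{thm}\label{local}
Suppose that Assumptions \ref{ass1} and \ref{ass2} hold. Fix $\tau>0$ and $\phi\in C_c^2(\C)$. Let $w_0\equiv w_0(N)\in\cA^\tau$, and let $\eta\equiv\eta(N)\to0$ with $N\eta^2/\log N\to\infty$. Then, in probability,
\begin{equation}\label{locallaw}
\frac1{N\eta^2}\sum_{i=1}^N\phi\Big(\frac{\lambda_i(X)-w_0}\eta\Big)-\frac1{\eta^2}\int\phi\Big(\frac{w-w_0}\eta\Big)\dd\rho_\Sigma(w)\longrightarrow0 .
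\end{equation}
\end{thm}

\begin{thm}\label{lsv}
Under Assumptions \ref{ass1} and \ref{ass2}, for every $\tau>0$,
\[
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\sup_{w\in\cA^\tau}\P\big(s_{\min}(X-w)\le\varepsilon/N\big)=0 .
\]
\end{thm}

\begin{rem}
The left side of \eqref{hom} vanishes if $M$ commutes with a transitive group of permutation matrices. This covers all circulant matrices and all convolution operators on finite groups, whether sparse or dense. By the resolvent identity, \eqref{hom} also holds for a perturbation of such a matrix by $o(N^{1/8})$ in Hilbert--Schmidt norm, for instance a banded Toeplitz matrix.
\end{rem}

\begin{rem}
By conditioning, the theorems apply to any random matrix with exchangeable rows that satisfies the two assumptions in probability. One example is $U\Sigma V^*$ with independent Haar matrices $U,V$, for which the left side of \eqref{hom} has bounded expectation. So the classical single ring theorem is a special case.

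Another example is the random $d$-regular digraph. Let $M$ be block diagonal with $d\times d$ blocks of ones, $d\ge2$. The nonzero eigenvalues of $PM$ are those of the adjacency matrix of the directed configuration model on $N/d$ vertices. Here $\rho_\sigma(\{|w|\le r\})=d(d-1)/(d^2-r^2)$ for $r\le\sqrt d$. Removing the atom at zero and normalizing gives the oriented Kesten--McKay law, recently proved in \cite{HH}.
\end{rem}

\begin{rem}
Neither condition in \eqref{adm} can simply be dropped from Theorem \ref{lsv}. If $M$ has constant row sums, then $w_M$ is always an eigenvalue of $X$. If $M^TM=I$, then $X$ is complex orthogonal, and $X-1$ is singular for half of all permutations. This can happen with $1\in\cR_\sigma$: take diagonal blocks $\left(\begin{smallmatrix}\cosh x&\mathrm i\sinh x\\-\mathrm i\sinh x&\cosh x\end{smallmatrix}\right)$ with $x\neq0$.
\end{rem}

\begin{rem}
The scale in Theorem \ref{local} is optimal up to the factor $\sqrt{\log N}$. For Haar matrices, \cite{BES} also gives the optimal error with overwhelming probability. We claim no rate in \eqref{locallaw}.
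\end{rem}

\subsection{Summary of previous results}

The single ring phenomenon was predicted by Feinberg and Zee \cite{FZ} and proved by Guionnet, Krishnapur and Zeitouni \cite{GKZ}. Their hypothesis on the smallest singular value was verified by Rudelson and Vershynin \cite{RV}. Benaych-Georges \cite{BG} obtained a local law on logarithmic scales, and Bao, Erd\H os and Schnelli \cite{BES} reached the scale $N^{-1/2+\varepsilon}$. Ho and Zhong \cite{HZ} treated deformations. All these works concern Haar matrices.

With discrete randomness, the known results concern particular families. The circular law holds for dense exchangeable arrays \cite{ACW}, for sums of many permutations \cite{BCZ}, and for regular digraphs of growing degree \cite{Cook,LLTTY}. For fixed degree, the global oriented Kesten--McKay law conjectured in \cite{BC} was proved by He and Huang \cite{HH}. Their proof uses graph expansion and reduction modulo primes, neither of which is available for a general complex matrix $M$.

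Several ideas below have precedents. Exposing the randomness one piece at a time is central to \cite{BES}, and Green functions are treated as martingales along a flow in \cite{vSW}. Gaussianity of approximate eigenvectors of random regular graphs was proved by Backhausz and Szegedy \cite{BS} by an entropy method, and is combined with switchings in \cite{HHW}. Our proof of Gaussianity is different, and is closer to the projection theorem of Diaconis and Freedman \cite{DF}. Removing a small singular value by a transposition, and then reversing the move, is a key step in \cite{HH}. Lemma \ref{annealed} is related to the quadrature principle of \cite{MSS}.

\subsection{Notational conventions}

The constants $c,C>0$ may depend on $S_+$, $\mu_\sigma$ and $\tau$. We write $\ntr$ for the normalized trace, $\|\cdot\|$ for the operator or Euclidean norm, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The entrywise product is $A\circ A'$, and $|A|^{\circ p}$ has entries $|A_{kl}|^p$. We use Schur's inequality $\|A\circ A'\|\le\|A\|\|A'\|$. Finally, $J:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

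\section{Preliminaries and main technical task}

\subsection{The limiting potential}

By the Cauchy--Schwarz inequality, $(\int(x^2+\omega^2)^{-1}\dd\mu_\sigma)^{-1}-\omega^2$ has a positive derivative in $\omega$. It increases from $r_-^2$ to $r_+^2$. Hence, for $r\in[r_-+\tau,r_+-\tau]$ and large $N$, the maximizer $\omega=\omega(r)$ is the unique solution of
\begin{equation}\label{omega}
\int\frac{\dd\mu_\Sigma(x)}{x^2+\omega^2}=\frac1{r^2+\omega^2},
\end{equation}
and $c\le\omega\le C$. On this annulus $u_\Sigma$ has uniformly bounded derivatives and converges to $u_\sigma$. Moreover, $\rho_\Sigma(\{|w|\le r\})=r\partial_ru_\Sigma=\omega^2/(r^2+\omega^2)$. The same formula for $\rho_\sigma$ shows that it is carried by $\cR_\sigma\cup\{0\}$, with mass $\mu_\sigma(\{0\})$ at the origin.

On the circle $w=r\mathrm e^{\mathrm i\varphi}$, the second quantity in \eqref{adm} is a nonnegative quadratic form in $(\cos\varphi,\sin\varphi)$ whose trace is bounded below. Therefore
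\begin{equation}\label{area}
\lim_{\tau\to0}\limsup_{N\to\infty}\operatorname{area}(\cR_\sigma\setminus\cA^\tau)=0 .
\end{equation}
Also, $\cA^{\tau/2}$ contains a $c$-neighborhood of $\cA^\tau$.

\subsection{Key technical inputs}

Our main task is the following estimate.

\begin{thm}\label{det}
Under Assumptions \ref{ass1} and \ref{ass2}, for every $\tau>0$ there is a constant $C$ such that
\[
\lim_{N\to\infty}\sup_{w\in\cA^\tau}\P\Big(\big|\log|\det(X-w)|-Nu_\Sigma(w)\big|>C\log N\Big)=0 .
\]
\end{thm}

It is complemented by an elementary upper bound.

\begin{lem}\label{annealed}
For every $w\neq0$, we have $\E|\det(X-w)|^2\le CN^4\mathrm e^{2Nu_\Sigma(w)}$.
\end{lem}

\begin{proof}
Expand $\det(w-X)=\sum_k(-1)^kw^{N-k}\Tr(\wedge^kP\wedge^kM)$. The representation $\wedge^k\C^N$ of the symmetric group is a sum of at most two irreducible ones, each of dimension at least $\binom Nk/N$ \cite[Proposition 3.12]{FH}. By Schur orthogonality, the $k$th term has second moment at most $2N|w|^{2(N-k)}e_k/\binom Nk$. Here $e_k$ is the $k$th elementary symmetric function of the eigenvalues of $M^*M$.

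Let $x=k/N$. We have $e_k\le\omega^{2(k-N)}\det(M^*M+\omega^2)$ and $\binom Nk^{-1}\le(N+1)x^k(1-x)^{N-k}$. Choose $\omega$ with $|w|^2/(|w|^2+\omega^2)=x$, passing to a limit if $k\in\{0,N\}$. The second moment is then at most $2N(N+1)x^N\det(M^*M+\omega^2)\le2N(N+1)\mathrm e^{2Nu_\Sigma(w)}$.
\end{proof}

\section{Proof of Theorems \ref{global} and \ref{local}}

\begin{proof}[Proof of Theorem \ref{global}]
The potentials $N^{-1}\log|\det(X-w)|$ are bounded in $L^2_{\rm loc}$, because $\|X\|\le S_+$. By Theorem \ref{det} and \eqref{area}, they converge to $u_\sigma$ in $L^1(\cR_\sigma)$, in probability. Pass to a subsequence along which this holds almost surely. Any weak limit $\mu$ of $\mu_X$ then has potential $u_\sigma$ almost everywhere on $\cR_\sigma$. Thus $\mu=\rho_\sigma$ on $\cR_\sigma$. By Jensen's formula, the two measures give equal mass to $\{|w|\le r\}$ for $r_-<r<r_+$. Letting $r\to r_\pm$ gives $\mu=\rho_\sigma$, since $\rho_\sigma$ has no atom at the origin unless $r_-=0$.
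\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For $w=w_0+\eta\zeta$, with $\zeta$ in a fixed large disc, set
\[
H(\zeta):=(N\eta^2)^{-1}\big(\log|\det(X-w)|-Nu_\Sigma(w)\big).
\]
The expression in \eqref{locallaw} equals $\frac1{2\pi}\int H\Delta\phi$, and $\Delta H\ge-C$.

Lemma \ref{annealed} shows that, with probability tending to one, the integral of $|\det(X-w)|^2\mathrm e^{-2Nu_\Sigma(w)}$ over $\cR_\sigma$ is at most $N^5$. The sub-mean inequality on discs of radius $1/N$ then gives $\sup H\le C\log N/(N\eta^2)=o(1)$.

Fix $\delta>0$ and cover the support of $\phi$ by $O(\delta^{-2})$ squares of side $\delta$. By Theorem \ref{det} and Fubini's theorem, with probability tending to one, each square contains a point where $H\ge-\delta^2$. The mean of $H$ over the disc of radius $2\delta$ around such a point is at least $-C\delta^2$. Together with the upper bound, this gives $\int_{\operatorname{supp}\phi}|H|\le C\delta^2$. Since $\delta$ is arbitrary, the proof is complete.
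\end{proof}

\section{Hermitization and a flow of Schur complements}

From now on $w\in\cA^\tau$. Multiplying $M$ by $\bar w/|w|$, we may assume that $w=r>0$. With $\omega=\omega(r)$, set
\[
\alpha:=\frac\omega{\sqrt{r^2+\omega^2}},\qquad\beta:=\frac r{\sqrt{r^2+\omega^2}},\qquad\kappa:=\frac1{\alpha\beta},\qquad\theta:=\frac\alpha\beta-\frac\beta\alpha .
\]
Both $\alpha$ and $\beta$ are bounded below.

\subsection{Systems}

A \emph{system of size $t$} consists of two disjoint $t$-element sets $\sR,\sC$ and a $t$-dimensional subspace $W\subset\C^{\sR}\oplus\C^{\sC}$. Let $\Pi$ be the orthogonal projection onto $W$. Define diagonal matrices by their values on $\sR$ and on $\sC$:
\[
D:=(\beta^2,\alpha^2),\qquad\Gamma:=(1,-1),\qquad\Theta:=(\alpha/\beta,\beta/\alpha)=\tfrac12(\kappa+\theta\Gamma).
\]
We encode the system by the bounded Hermitian matrix $Y:=\kappa(\Pi-D)$. It satisfies
\begin{equation}\label{ward}
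Yf=\Theta f\ \ (f\in W),\qquad Yg=-\Theta^{-1}g\ \ (g\in W^\perp),\qquad Y^2=I+\tfrac\theta2(\Gamma Y+Y\Gamma).
\end{equation}
An \emph{edge} is a pair $B=\{i,j\}$ with $i\in\sR$ and $j\in\sC$. A vector $f\in W$ is \emph{closed} at $B$ if $\alpha f_i=\beta f_j$. A vector $g\in W^\perp$ is closed at $B$ if $\beta g_i=-\alpha g_j$.

The initial system has size $N$. Its sets $\sR$ and $\sC$ index the rows and columns of $M$, and $W:=\{(Mx,\omega x):x\in\C^N\}$. Thus
\begin{equation}\label{blocks}
\Pi=\begin{pmatrix}I-\omega^2(MM^*+\omega^2)^{-1}&\omega M(M^*M+\omega^2)^{-1}\\ \omega(M^*M+\omega^2)^{-1}M^*&\omega^2(M^*M+\omega^2)^{-1}\end{pmatrix}.
\end{equation}
The permutation gives a perfect matching, consisting of the edges $\{i,j\}$ with $P_{ji}=1$. Let $\cP$ be the direct sum of copies of $J$ over these edges.

\begin{lem}\label{herm}
We have
\[
|\det(Y-\cP)|=|\det(X-r)|^2\mathrm e^{-2Nu_\Sigma(r)},\qquad s_{\min}(X-r)\ge c\,s_{\min}(Y-\cP).
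\]
\end{lem}

\begin{proof}
The matrix $\Pi_\cP:=D+\kappa^{-1}\cP$ is the projection onto the vectors with $\alpha f_i=\beta f_j$ at all edges, and $Y-\cP=\kappa(\Pi-\Pi_\cP)$. The difference $\Pi-\Pi_\cP$ acts as $I-\Pi_\cP$ on $W$ and as $-\Pi_\cP$ on $W^\perp$. These two blocks have determinants of equal modulus, being complementary minors of a unitary matrix. In orthonormal coordinates on its target, the first block sends $(Mx,\omega x)$ to $\alpha(X-r)x$. So its determinant has modulus $\alpha^N|\det(X-r)|\det(M^*M+\omega^2)^{-1/2}$. Both claims follow.
\end{proof}

\subsection{Closing an edge}

For an edge $B=\{i,j\}$ with $Z:=|1-Y_{ij}|^2-Y_{ii}Y_{jj}\ne0$, put
\begin{equation}\label{K}
K:=(J-Y_{BB})^{-1}=\frac1Z\begin{pmatrix}Y_{jj}&1-Y_{ij}\\1-Y_{ji}&Y_{ii}\end{pmatrix}.
\end{equation}
We extend $K$ by zero to a $2t\times2t$ matrix, and write $J_B$ for the same extension of $J$. For a row vector $a$, define
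\begin{equation}\label{step}
Y':=(Y+YKY)|_{B^c},\qquad a':=(a+aKY)|_{B^c}.
\end{equation}
Thus $Y'$ is the Schur complement of $Y-J_B$. We call $a$ \emph{primal} if $a^*\in W$, and \emph{dual} if $a^*\in W^\perp$.

\begin{lem}\label{close}
The matrix $Y'$ encodes a system $W'$ of size $t-1$. Restriction to $B^c$ maps the vectors of $W$ closed at $B$ bijectively onto $W'$, and those of $W^\perp$ bijectively onto $W'^\perp$. For such a vector $f$, with restriction $f'$, we have $af=a'f'$.

Primal rows remain primal and dual rows remain dual. For two primal rows, respectively two dual rows,
\begin{equation}\label{gram}
a'b'^*=ab^*\pm\kappa\,aKb^* .
\end{equation}
\end{lem}

\begin{proof}
If $f\in W$ is closed at $B$, then $(\Theta f)_B=Jf_B$. The equation $Yf=\Theta f$ therefore reads $f_B=KY_{BB^c}f'$ and $Y'f'=\Theta f'$. The same holds in $W^\perp$, with $-\Theta^{-1}$ in place of $\Theta$. The two restricted spaces have dimension at least $t-1$. They lie in the eigenspaces of $D+\kappa^{-1}Y'$ for the eigenvalues $1$ and $0$. This proves the first three claims. If $a$ annihilates $W^\perp$, then $a'$ annihilates $W'^\perp$, and likewise for $W$.

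Let $\hat a=a+aKY$, so that $\hat a_B=a_BKJ$. For primal rows, \eqref{ward} gives
\[
a'b'^*=\hat a\hat b^*-\hat a_B\hat b_B^*=ab^*+a_B\big(\Theta K+K\Theta+K(Y^2)_{BB}K-K^2\big)b_B^* .
\]
Since $Y_{BB}=J-K^{-1}$ and $J$ anticommutes with $\Gamma$, the last two terms add up to $-\frac\theta2(K\Gamma+\Gamma K)$. So the bracket equals $\kappa K$. For dual rows, replace $\Theta$ by $-\Theta^{-1}=\frac12(-\kappa+\theta\Gamma)$.
\end{proof}

We realize $P$ as follows. Label $\sR$ by $1,\dots,N$ and $\sC$ by $\hat1,\dots,\hat N$, independently and uniformly. The $k$th edge is $\{k,\hat k\}$. Let $Y^{(t)}$ be the matrix obtained by closing all edges $k>t$ through one Schur complement. The proof above shows that it encodes a system $W_t$ of size $t$. If the Schur complement does not exist, let $Y^{(t)}$ be an isolated cemetery state. By construction:
\begin{equation}\label{inv}
\begin{gathered}\text{the law of $(Y^{(t')})_{t'\ge t}$ is invariant under}\\ \text{separate permutations of $1,\dots,t$ and of $\hat1,\dots,\hat t$.}\end{gathered}
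\end{equation}
The time $t$ decreases from $N$. The \emph{state} at time $t$ is $(Y^{(t')})_{t'\ge t}$ up to these relabelings. Given the state, the next edge is uniform among the $t^2$ pairs, and $\E_t$ denotes the average over it. We write $\Delta$ for the increment in one step.

\subsection{Outline of the strategy of proof}

The determinant in Lemma \ref{herm} is the product of the pivots $Z$. Equation \eqref{omega} and Assumption \ref{ass2} say that the diagonal of $Y$ is initially almost zero. In Section \ref{s.flow} we show that this persists, and that the pivots are controlled, until a large constant number $s$ of edges is left.

These estimates cannot exclude an exact cancellation in the last $s$ steps. For this we let $N\to\infty$ and obtain an infinite exchangeable linear system. In Section \ref{s.gauss} we prove that all its solutions have Gaussian entries. In Section \ref{s.last} we conclude that a transposition always lowers a positive corank and never raises a zero one. Since a transposition preserves the law, the corank vanishes.

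\section{Stability of the flow}\label{s.flow}

Let $E$ be the $2t\times2$ matrix whose columns are the indicators of $\sR$ and $\sC$, and put $[Q]:=t^{-1}E^TQE$. Set
\[
V:=\frac1t\sum_kY_{kk}^2,\qquad m:=\frac1{2t}\Tr\Gamma Y,\qquad\chi:=-\frac1{2t}\Tr(\Gamma Y\Gamma Y).
\]
Since $\Tr Y=0$, the diagonal of $Y$ has mean $m$ on $\sR$ and $-m$ on $\sC$. By \eqref{ward}, the two row sums of $[|Y|^{\circ2}]$ are equal. Hence
\begin{equation}\label{chi}
[|Y|^{\circ2}]=\begin{pmatrix}\mathsf a&\mathsf b\\\mathsf b&\mathsf a\end{pmatrix},\qquad\mathsf a+\mathsf b=1+\theta m,\qquad\chi=\mathsf b-\mathsf a .
\end{equation}
With $\epsilon_t:=t/N+t^{-1/4}$, we shall propagate the bounds
\begin{gather}
V\le t^{-2/3},\qquad|m|\le t^{-3/5},\label{G1}\\
\|[Y]\|+\|[Y\circ Y]\|+\|[|Y|^{\circ4}]\|+|\chi|\le C_1\epsilon_t .\label{G2}
\end{gather}
Call an edge \emph{bad} if $|Y_{ij}|>1-c_0$ or $|Y_{ii}Y_{jj}|>c_0^2/2$, with $c_0$ as in Lemma \ref{init} below. For any other edge, $Z\ge c_0^2/2$. Let $\cG_s$ be the event that \eqref{G1} and \eqref{G2} hold for all $t\ge s$, and that no bad edge is chosen at a time $t>s$. Throughout, $s\ge s_0$ for a large constant $s_0$.

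\begin{prop}\label{flow}
There are constants $C_1,C$ such that, uniformly in $w\in\cA^\tau$,
\[
\lim_{s\to\infty}\liminf_{N\to\infty}\P(\cG_s)=1,\qquad\lim_{N\to\infty}\P\Big(\cG_s,\ \Big|\sum_{t>s}\log Z_t\Big|>C\log N\Big)=0 .
\]
\end{prop}

\subsection{Initial data}

\begin{lem}\label{init}
At time $N$, we have $m=0$ and $V\le CN^{-3/4}$. There is $c_0>0$ such that, for each even $p\ge4$, the row sums of $[|Y|^{\circ p}]$ are at most $(1-2c_0)^{p-2}+o(1)$. If $\mathsf Q$ is one of
\begin{equation}\label{list}
J[Y],\qquad J[Y\circ Y],\qquad J[|Y|^{\circ p}],\qquad\chi,
\end{equation}
then $\|(1-x\mathsf Q)^{-1}\|\le C$ for $0\le x\le1$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{blocks}, \eqref{omega} and \eqref{hom}. Since $\mu_\sigma$ is not a point mass, \eqref{blocks} also gives $\mathsf a,\mathsf b\ge c$. In particular $\chi\le1-c$.

Taking difference quotients in $\omega$ in \eqref{hom} shows that $N^{-1}\sum_k|(G^2)_{kk}-\ntr G^2|^2\to0$. So all but $o(N)$ rows of $Y$ have squared norm $\mathsf a+o(1)$ in the diagonal block, and $\mathsf b+o(1)$ in the other block. For small $c_0$, the entries of these rows have modulus at most $1-2c_0$. This proves the claims about $[|Y|^{\circ p}]$.

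Write $[Y\circ Y]=\left(\begin{smallmatrix}q&\mathsf b'\\\bar{\mathsf b}'&q'\end{smallmatrix}\right)$. The numbers $q,q'$ are real, of modulus at most $\mathsf a$. The second condition in \eqref{adm} gives $\Re\mathsf b'\le\mathsf b-c$. The eigenvalues of $J[Y\circ Y]$ are $\Re\mathsf b'\pm(qq'-(\Im\mathsf b')^2)^{1/2}$. Their real parts are therefore at most $1-c$.

Finally, let $e=(\beta,\alpha)^T$ and $e'=(\alpha,-\beta)^T$. Then $J-x[Y]=\kappa(ee^T-A)$, where $A=x[\Pi]+(1-x)[D]$. Testing against the constant vector, one finds that the distance from $N^{-1/2}Ee$ to $W$, and that from $N^{-1/2}Ee'$ to $W^\perp$, are at least $c|r-w_M|$. Hence $e^TAe\le1-c$ and $e'^TAe'\ge c$. In the basis $e,e'$, the Hermitian matrix $ee^T-A$ has diagonal entries of opposite signs, both bounded away from zero. So its determinant is bounded away from zero.
\end{proof}

\subsection{One-step estimates}

We stop the process when \eqref{G1} fails or a bad edge is chosen. At a bad edge, each tracked quantity makes one last fictitious step, given by its increment formula with $K=0$. This avoids indicator functions.

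Assume \eqref{G1} at time $t$. Then $\E_t\|Y_{BB}\|^2\le Ct^{-2/3}$. For every edge, bad or not, \eqref{K} gives
\begin{equation}\label{Kexp}
K_{ii}=Y_{jj}\big(1+O(|Y_{jj}|+|Y_{ij}|)\big),\qquad K_{ij}=1+Y_{ji}+O\big(|Y_{ij}|^2+|Y_{ii}Y_{jj}|\big),
\end{equation}
and the same with $i$ and $j$ exchanged. The matrix $(|Y_{ij}|^2+|Y_{ii}Y_{jj}|)_{ij}$ has norm at most $C(1+tV)$. Averaging \eqref{Kexp}, we obtain in operator norm
\begin{equation}\label{EK}
\E_tK=t^{-2}EJE^T-\frac mt\Gamma+O(t^{-5/3})=t^{-2}EJE^T+O(t^{-8/5}).
\end{equation}
Row $i$ of $K-J_B$ is $O(|Y_{jj}|+|Y_{ij}|)$, and symmetrically for row $j$. So, for every row vector $a$ and every $q\ge2$,
\begin{equation}\label{Kerr}
\E_t\|a(K-J_B)\|^q\le C_q\,t^{-5/3}\sum_l|a_l|^q .
\end{equation}
We also use that $\E_t|A_{ij}|^2\le\|A\|^2/t$ for any matrix $A$. Finally, set $F:=YE-EJ$, so that $\|F\|_2^2\le Ct$.

\begin{lem}\label{riccati}
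Let $\mathsf Q_t$ be one of the quantities \eqref{list} at time $t$, and let
\[
\mathsf Q_t^0:=\tfrac tN\mathsf Q_N\big(1-(1-\tfrac tN)\mathsf Q_N\big)^{-1}.
\]
With probability at least $1-Cs^{-1/6}$, we have $\|\mathsf Q_t-\mathsf Q_t^0\|\le Ct^{-1/4}$ at all times $t\ge s$ reached by the process. Here $C$ may depend on $p$.
\end{lem}

\begin{proof}
Let $Q$ be an entrywise product of $p\ge1$ factors, each equal to $Y$ or $\bar Y$. We claim that
\begin{equation}\label{ric}
\E_t\Delta(t[Q])=-2[Q]+[Q]J[Q]+O(t^{-1/3}),\qquad\E_t\|\Delta(t[Q])\|^2\le Ct^{1/3}.
\end{equation}

For $p=1$, the matrix $Y'$, extended by zero, equals $(Y-J_B)+(Y-J_B)K(Y-J_B)$. Thus $\Delta(t[Y])=F^*KF-J$, and \eqref{ric} follows from \eqref{EK} and \eqref{Kerr}.

For $p\ge2$, write
\[
Y'=Y^0+Y_{\cdot i}Y_{j\cdot}+Y_{\cdot j}Y_{i\cdot}+L,
\]
where $Y^0$ is $Y$ with the rows and columns in $B$ set to zero. The matrix $L$ has bounded rank and $\|L\|\le C\|Y_{BB}\|$. Expand the entrywise product. By Schur's inequality, every term other than the product of the $Y^0$ has bounded block sums. Terms containing $L$ contribute $O(\|Y_{BB}\|)$. With the same error, $Y^0$ can be replaced by $Y$ in terms containing a rank-one factor. Three kinds of terms remain.

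The product of the $Y^0$ has a bounded increment with mean $-2[Q]+O(t^{-1/3})$. The terms $Q_{\cdot i}Q_{j\cdot}+Q_{\cdot j}Q_{i\cdot}$ give $[Q]J[Q]$ in expectation. All other terms are mixed, and have expectation $O(t^{-1/2})$. Indeed, if a mixed term contains no factor $Y$, or only one of the two rank-one matrices, its block sums contain the $(i,j)$ or $(j,i)$ entry of a bounded matrix as a factor. Otherwise they are bounded by $C\sum_k|Y_{ki}Y_{kj}|^2$. This proves \eqref{ric}.

By \eqref{ric}, and by \eqref{chi} in the case of $\chi$,
\[
\Delta\mathsf Q_t=t^{-1}(-\mathsf Q_t+\mathsf Q_t^2)+O(t^{-4/3})+\xi_t,
\]
where the $\xi_t$ are martingale differences of variance $O(t^{-5/3})$. The function $\mathsf Q^0$ solves $-t\partial_t\mathsf Q^0=-\mathsf Q^0+(\mathsf Q^0)^2$, and $\|\mathsf Q^0_t\|\le Ct/N$ by Lemma \ref{init}. Apply Doob's inequality on dyadic blocks. Outside an event of probability $Cs^{-1/6}$, it gives $\|\sum_{t'>t}\xi_{t'}/(t'-1)\|\le t^{-5/4}$ for all $t\ge s$. Then $d_t:=\|\mathsf Q_t-\mathsf Q^0_t\|$ satisfies
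\[
\frac{d_t}t\le Ct^{-5/4}+C\sum_{t'>t}\frac{t'/N+d_{t'}}{t'}\,\frac{d_{t'}}{t'} .
\]
As long as $d_{t'}\le t'^{-1/5}$, Gr\"onwall's inequality gives $d_t\le Ct^{-1/4}$. For large $s_0$ this closes the induction.
\end{proof}

\subsection{Proof of Proposition \ref{flow}}

Lemma \ref{riccati} gives \eqref{G2} for a suitable $C_1$. We add the failure of \eqref{G2} to the stopping rule, here and in the later sections.

\emph{The mean.} We have
\[
\Delta(\Tr\Gamma Y)=-(Y_{ii}-Y_{jj})+\Tr(KY\Gamma Y)+O(\|Y_{BB}\|^2).
\]
By \eqref{EK} and \eqref{Kexp}, this gives $\E_t\Delta m=(t-1)^{-1}(\chi m+O(t^{-2/3}))$ and $\E_t|\Delta m|^2\le Ct^{-8/3}$. Outside an event of probability $Cs^{-1/3}$, the martingale part is at most $t^{-2/3}$ for all $t\ge s$. Since $\sum_t\epsilon_t/t\le C$, Gr\"onwall's inequality yields $|m|\le Ct^{-2/3}<t^{-3/5}$.

\emph{The diagonal.} Consider $tV=\sum_kY_{kk}^2$. Removing $i$ and $j$ contributes $-V$ in expectation. The remaining entries change by $(YKY)_{kk}$. By \eqref{EK}, the linear term $2\sum_kY_{kk}\E_t(YKY)_{kk}$ is at most
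\[
C/t+Ct^{-3/5}\sqrt V\le C/t+Ct^{-1/10}V .
\]
Omitting $k\in B$ from this sum costs at most $Ct^{-1/3}V+C/t$, by \eqref{Kexp}. For the quadratic term, use
\[
|(YKY)_{kk}|\le C\big(|Y_{ki}Y_{kj}|+|Y_{ki}|^2|Y_{jj}|+|Y_{kj}|^2|Y_{ii}|\big).
\]
By \eqref{G2}, its expected sum of squares is at most $C/t+C\epsilon_tV$. Altogether,
\[
\E_tV'\le\big(1+C(\epsilon_t+t^{-1/10})/t\big)V+Ct^{-2}.
\]
The maximal inequality gives $\P(\max_{t'\ge t}V_{t'}>x)\le C(N^{-3/4}+t^{-1})/x$. Summing over dyadic $t$, the first bound in \eqref{G1} fails with probability at most $C(N^{-1/12}+s^{-1/3})$.

\emph{Bad edges.} At time $t$, the probability that $|Y_{ii}Y_{jj}|>c_0^2/2$ is at most $CV^2\le Ct^{-4/3}$. The probability that $|Y_{ij}|>1-c_0$ is at most $t^{-1}(1-c_0)^{-p}\|[|Y|^{\circ p}]\|$. By Lemmas \ref{init} and \ref{riccati}, the total probability of a bad edge is at most
\[
C\Big(\frac{1-2c_0}{1-c_0}\Big)^p+C_ps^{-1/6}+o(1),
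\]
with $C$ independent of $p$. Choosing first $p$ and then $s$ large proves the first claim.

\emph{The pivots.} Put $\log Z:=0$ at a bad edge. In all cases,
\[
\log Z=-2\Re Y_{ij}-Y_{ii}Y_{jj}+O(|Y_{ij}|^2+Y_{ii}^2Y_{jj}^2).
\]
We have $\E_tY_{ij}=O(1/t)$ and $\E_tY_{ii}Y_{jj}=-m^2$. So the conditional mean and second moment of $\log Z$ are both $O(1/t)$. Chebyshev's inequality gives the second claim. \qed

\section{Gaussian solutions}\label{s.gauss}

\subsection{Transport of rows}

Let $a$ be a primal or dual row at some time, transported by \eqref{step} along the stopped process. Put $h:=aE\in\C^2$.

\begin{lem}\label{transport}
For every integer $p\ge1$ and at every later time $t\ge s_0$,
\[
\E\|a^{(t)}\|^{2p}\le C_p\|a\|^{2p},\qquad\E\sum_{t>s_0}t^{-2}\|h^{(t)}\|^2\le C\|a\|^2 .
\]
\end{lem}

Every row is the sum of a primal and a dual one, so these bounds hold for all rows.

\begin{proof}
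The identity $\hat a_B=a_BKJ$ gives $\Delta h=aKF$. By \eqref{EK} and \eqref{Kerr},
\[
\E_t\Delta h=t^{-1}h(J[Y]-I)+O(t^{-11/10}\|a\|),\qquad\E_t\|\Delta h\|^2\le Ct^{-2/3}\|a\|^2 .
\]
Consequently,
\begin{equation}\label{hrec}
\E_t\|h'\|^2\le\Big(1-\frac{7/4-C\epsilon_t}t\Big)\|h\|^2+Ct^{-2/3}\|a\|^2 .
\end{equation}
For two rows of the same kind, \eqref{gram} gives
\begin{equation}\label{gramrec}
\begin{gathered}
|\E_t\Delta(ab^*)|\le Ct^{-2}\|aE\|\|bE\|+Ct^{-8/5}\|a\|\|b\|,\\
\E_t|\Delta(ab^*)|^2\le Ct^{-5/3}\|a\|^2\|b\|^2 .
\end{gathered}
\end{equation}
Let $\Phi:=\|a\|^2+A\|h\|^2/t$, with $A$ a large constant. Since $\|h\|^2\le2t\|a\|^2$, it is comparable to $\|a\|^2$. The preceding estimates yield
\[
\E_t\Delta\Phi\le-t^{-2}\|h\|^2+C(\epsilon_t/t+t^{-8/5})\Phi,\qquad\E_t|\Delta\Phi|^2\le Ct^{-5/3}\Phi^2,
\]
and $|\Delta\Phi|\le C\Phi$. By Taylor's formula, $\E_t\Delta\Phi^p\le C_p(\epsilon_t/t+t^{-8/5})\Phi^p$. The coefficient is summable, and both claims follow.
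\end{proof}

\subsection{The limiting system}

Take any sequence $w_N\in\cA^\tau$. Each $Y^{(t)}$ lies in a compact set that does not depend on $N$. Pass to a subsequence along which $\alpha$ and the law of $(Y^{(t)})_{t\ge1}$ converge. Until the end of Subsection \ref{s.corank}, we work with the limit.

The limit satisfies \eqref{inv}. Define $\cG_s$ as before, now with $\epsilon_t=t^{-1/4}$. Its defining conditions are closed, so $\P(\cG_s)\to1$ as $s\to\infty$. On $\cG_s$, the matrices with $t\ge s$ are related by \eqref{step}. Thus all one-step estimates, and Lemma \ref{transport}, apply to the limit.

Let $\cU_s$ be the space of vectors $f$, indexed by all $k$ and $\hat k$, with two properties: $f$ is closed at every edge $k>s$, and its restriction to the first $t$ edges lies in $W_t$ for all large $t$. Define $\cU_s^\vee$ in the same way from $W_t^\perp$. On $\cG_s$, Lemma \ref{close} shows that restriction identifies $\cU_s$ with $W_s$, and $\cU_s^\vee$ with $W_s^\perp$. For $k>s$, the functionals $f\mapsto\alpha f_k$ and $g\mapsto\beta g_k$ are then represented by a primal row $a_k$ and a dual row $b_k$. These rows start at time $k$ as $\alpha e_k^*\Pi$ and $\beta e_k^*(I-\Pi)$, and are transported by \eqref{step}.

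By \eqref{inv}, the law of $(\cU_s,\cU_s^\vee)$ is invariant under finitary permutations of the edges $k>s$. Consider the invariant event that these two spaces restrict injectively onto orthogonal subspaces of dimension $s$. It contains $\cG_s$. On this event we apply de Finetti's theorem. Conditionally on the invariant $\sigma$-algebra, which determines $W_s$, the pairs $(a_k,b_k)$, $k>s$, are independent with a common random law $\nu_s$.

\begin{thm}\label{gauss}
Almost surely on $\cG_s$, the following holds for all $f\in W_s$ and $g\in W_s^\perp$. Under $\nu_s$, the variable $\Re af+\Re bg$ is a centered Gaussian whose variance is the sum of the variances of the two terms. If $f\ne0$, then $af$ is not $\nu_s$-almost surely zero. The same is true of $bg$ if $g\neq0$.
\end{thm}

\subsection{Overlaps}

We first study the inner products of the rows at a large time $t$. There they are sums of many small increments.

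\begin{lem}\label{clt}
Fix $p\ge2$. For every $t$ there are an integer $k_0$ and events $\mathcal T_k\subset\cG_t$, $k>k_0$, determined by the state at time $t$, with the following properties. As $t\to\infty$, $\inf_k\P(\mathcal T_k)\to1$. Replace the rows $a_k,b_k$ at time $t$ by zero off $\mathcal T_k$. They then have norm at most one. For any fixed number of distinct indices greater than $k_0$, the variables
\[
\sqrt t\,\Re a_ka_l^*,\qquad\sqrt t\,\Re b_kb_l^*\qquad(k<l)
\]
converge jointly in law to independent $N(0,1/(4\kappa^2))$ variables, and have bounded moments of order $2p$. These statements are uniform in the indices.
\end{lem}

\begin{proof}
We take $t_1$ large in terms of $t$, and $k_0$ large in terms of $t_1$. The running time is denoted by $n$. Let $a$ stand for $a_k$ or $b_k$, and put $\Psi:=\sum_l|a_l|^4$ and $\varepsilon:=1/(2p)$. Let $\mathcal T_k$ be the event that $\cG_t$ holds and that both rows satisfy
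\begin{equation}\label{trunc}
\|a\|\le1,\quad\|h\|\le n^{1/5}\quad(t\le n<k),\qquad\Psi\le n^{-1+\varepsilon}\quad(t\le n\le t_1).
\end{equation}
We stop a row when it violates one of these conditions.

\emph{Step 1: norms.} Just after edge $k$ is closed, $\|h\|$ is tight, since $\E_k(\|F_i\|^2+\|F_j\|^2)\le C$. By \eqref{gram}, at that time $\|a\|^2=\kappa^{-2}+o(1)$, in probability as $k\to\infty$. Its inner product with any given older row is $o(1)$, because the entries of the older row on a random edge are small. Note that $\kappa^{-2}\le1/4$.

Iterating \eqref{hrec} gives $\E\|h^{(n)}\|^2\le Cn^{1/3}+C(n/k)^{3/2}\|h^{(k-1)}\|^2$, conditionally on the starting row. The maximal inequality on dyadic blocks shows that the bound on $h$ in \eqref{trunc} fails with probability at most $Ct^{-1/15}+o(1)$. Under that bound, the drift in \eqref{gramrec} is $O(n^{-8/5})$. Hence, with probability tending to one, the squared norms stay within $o(1)$ of $\kappa^{-2}$, and the inner products of different rows stay $o(1)$. Moreover, by taking $t_1$ large, the latter can be made arbitrarily small in probability at time $t_1$.

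\emph{Step 2: delocalization.} Let $\delta:=aKY$, so that $a_l'=a_l+\delta_l$. We use
\[
|a_l+\delta_l|^4\le|a_l|^4+4|a_l|^2\Re(\bar a_l\delta_l)+C|a_l|^2|\delta_l|^2+C|\delta_l|^4 .
\]
Removing $i$ and $j$ contributes $-\Psi/n$ to $\E_n\Delta\Psi$. Since $\|a\E_nK\|\le Cn^{-13/10}$, the linear terms contribute at most $C\Psi^{3/4}n^{-13/10}$. At a good edge $\delta_B=a_B(K-J)J$, so omitting $l\in B$ from them costs at most $C\Psi n^{-7/6}$, by \eqref{Kerr} and H\"older's inequality.

Next write $\delta=a_iY_{j\cdot}+a_jY_{i\cdot}+a(K-J_B)Y$. By \eqref{Kerr} and \eqref{G2}, the remaining terms contribute at most
\[
C\big(n^{-2}+n^{-5/3}\Psi^{1/2}+n^{-5/4}\Psi\big).
\]
Young's inequality now gives $\E_n\Delta\Psi\le-\Psi/(2n)+Cn^{-2}$. Thus $\E\Psi\le C/n+C(n/k)^{1/2}$. For large $k_0$, the maximal inequality shows that the last condition in \eqref{trunc} fails with probability at most $Ct^{-\varepsilon}$. This proves $\P(\mathcal T_k)\to1$.

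\emph{Step 3: quadratic sums.} Let $a,b$ be any two of the rows, possibly equal, and let $n\le t_1$. Consider $\mathbf q=(a\circ b)E$ with $Q=Y\circ Y$, or $\mathbf q=(a\circ\bar b)E$ with $Q=|Y|^{\circ2}$. Then
\[
\E_n\Delta\mathbf q=n^{-1}\mathbf q(J[Q]-I)+O(n^{-13/10}),\qquad\E_n\|\Delta\mathbf q\|^2\le Cn^{-5/3}.
\]
Indeed, removing $i,j$ gives $-\mathbf q/n$. The terms linear in the increments have the form $aKx$ or $bKx$, or its conjugate, with a bounded vector $x$. Their mean is $O(n^{-13/10})$. In the product of the two increments, the terms with coefficients $a_ib_i$ and $a_jb_j$ (or $a_i\bar b_i$ and $a_j\bar b_j$) give $n^{-1}\mathbf qJ[Q]$. The terms with one index $i$ and one index $j$ have mean $O(n^{-2})$. Replacing $K$ by $J_B$, and including $l\in B$ in the sums, costs $O(n^{-4/3})$ by \eqref{Kerr}. The second moment bound follows from \eqref{Kerr} and \eqref{trunc}.

By \eqref{G2} and \eqref{chi}, the vector $(a\circ b)E$ has mean square at most $C(n/t_1+n^{-3/5})$. So does the difference of the two components of $(a\circ\bar b)E$. The sum of those components is $ab^*$. It vanishes for a primal and a dual row, and is otherwise given by Step 1. Hence, for $t\le n\ll t_1$, all these block sums are $o(1)$ in probability, with one exception: $(a\circ\bar a)E=\frac1{2\kappa^2}(1,1)+o(1)$.

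\emph{Step 4: the central limit theorem.} Let $a,b$ be different rows of the same kind. By \eqref{gram}, the increment of $\Re ab^*$ is
\[
\pm\kappa\,\Re(a_i\bar b_j+a_j\bar b_i)\pm\kappa\,\Re a(K-J_B)b^* .
\]
The total drift from $t_1$ to $t$ is $O(t^{-3/5})=o(t^{-1/2})$. By \eqref{Kerr} and $\max_l|b_l|\le\Psi^{1/4}$, the second term has conditional second moment $o(n^{-2})$.

The conditional covariances of the first terms, for any two pairs of rows, are $n^{-2}$ times sums of products of the block sums in Step 3. They are $O(n^{-2})$. In probability, they equal $(1+o(1))/(4\kappa^2n^2)$ for equal pairs and $o(n^{-2})$ for different pairs.

For $4\le q\le2p$, \eqref{Kexp} and \eqref{trunc} bound the conditional $q$th moment of the increment by $Cn^{-5/3}n^{-(1-\varepsilon)q/2}$. The sum over $n>t$ is $o(t^{-q/2})$. The martingale central limit theorem and the Burkholder--Rosenthal inequality \cite{HaHe} now give both claims. The values at time $t_1$ are negligible by Step 1.
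\end{proof}

\subsection{Proof of Theorem \ref{gauss}}

Regard rows as vectors in a real Euclidean space. Let $\nu$ be a law on pairs $(a,b)$, and take four independent samples from it. Put
\[
T_p(\nu):=\E_\nu(a_1+b_1)^{\otimes p}-\E_\nu\big(2^{-1/2}(a_1+a_2+b_3+b_4)\big)^{\otimes p}.
\]
We show that $T_p(\nu_s)=0$ on $\cG_s$ for every $p\ge1$.

Let $\hat\nu$ be the empirical law of the truncated rows of Lemma \ref{clt} at time $t$, with $k_0<k\le k_0+t^p$. Put $T:=T_p(\hat\nu)$. Expanding $\|T\|^2$ gives three $p$th moments of inner products, with coefficients $1,-2,1$. Coinciding indices contribute $O(t^{-p})$. For distinct indices, each of the three inner products, multiplied by $\sqrt t$, converges to $N(0,1/(2\kappa^2))$, together with its $p$th moment. Therefore
\begin{equation}\label{Tsmall}
\E\|T\|^2=o(t^{-p/2}).
\end{equation}

Condition on the state at time $t$. Let $\cE$ be the $2t\times2s$ matrix that transports rows from time $t$ to time $s$, set to zero off $\cG_s$. Let $\cE'$ be a conditionally independent copy. Lemma \ref{transport}, applied to the $2t$ coordinate rows, gives $\E\|\cE'\|_2^{2p}\le C_pt^p$. Applied to the $2s$ rows of $\cE'^*$, it gives $\E\|\cE'^*\cE\|_2^{2p}\le C_{p,s}t^p$. Bounding an operator norm by a Hilbert--Schmidt norm, we obtain, conditionally,
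\[
\E\|T\cE^{\otimes p}\|^2\le\|T\|^2\,\big\|\E(\cE\cE^*)^{\otimes p}\big\|_2=\|T\|^2\Big(\E\big(2\|\cE'^*\cE\|_2^2\big)^p\Big)^{1/2}\le C_{p,s}\,t^{p/2}\|T\|^2 .
\]
By \eqref{Tsmall}, $T\cE^{\otimes p}\to0$ in probability as $t\to\infty$.

On $\cG_s$, this tensor is $T_p$ of the empirical law of the truncated rows at time $s$. By Lemma \ref{transport}, the untruncated rows have bounded moments of all orders on $\cG_s$. The expected fraction of truncated rows tends to zero. So the truncation is negligible, by the Cauchy--Schwarz inequality, and the law of large numbers gives $T_p(\nu_s)=0$.

Test this identity against $f^{\otimes p}$, with $f\in W_s$. It says that $\Re af$ has the same moments as $2^{-1/2}$ times the sum of two independent copies. So all its cumulants except the second vanish, and it is a centered Gaussian. The same holds for $\Re bg$. Testing against $(f+g)^{\otimes p}$ gives the first claim.

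Suppose that $af=0$ $\nu_s$-almost surely. Then the extension of $f$ vanishes on all edges $k>s$. By \eqref{ward}, the restriction of $Y^{(t)}$ to the first $s$ edges maps $f$ to $\Theta f$, for every $t\ge s$. By \eqref{inv} and \eqref{G1}, this restriction tends to zero in probability as $t\to\infty$. Hence $f=0$. The argument for $g$ is the same. \qed

\section{The last edges}\label{s.last}

\subsection{The corank of the limiting system}\label{s.corank}

For $f\in\bigcup_s\cU_s$ and $g\in\bigcup_s\cU_s^\vee$, set
\[
v^+(k):=\alpha f_k,\quad v^-(k):=\beta f_{\hat k},\qquad u^+(k):=\beta\bar g_k,\quad u^-(k):=-\alpha\bar g_{\hat k}.
\]
We call these primal and dual \emph{solutions}. Write $v=\frac12(v^++v^-)$ for the mean and $\partial v=v^+-v^-$ for the jump, and likewise for $u$. The jumps are finitely supported. Orthogonality of $W_t$ and $W_t^\perp$ gives
\begin{equation}\label{green}
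\sum_k\big(u(k)\,\partial v(k)+v(k)\,\partial u(k)\big)=0 .
\end{equation}

Theorem \ref{gauss} has the following consequence on $\cG_s$. If $v\ne0$ and $u$ have jumps only in the first $s$ edges, then the $\nu_s$-law of $v(k)-u(k)$ has no atoms. Indeed, for some $\varphi$, the real part of $\mathrm e^{\mathrm i\varphi}(v(k)-u(k))$ is a nondegenerate Gaussian. In particular, $v(k)$ has no atoms. The same is true of $u(k)$ if $u\neq0$.

Let $\mathsf d$ be the dimension of the space of primal solutions without jumps. On $\cG_s$ it is the dimension of $W_s\cap\operatorname{ran}\Pi_{\cP_s}$, where $\cP_s$ is the matching of the first $s$ edges. Thus $\mathsf d<\infty$ almost surely. The dual solutions without jumps form a space of the same dimension. On $\cG_s$, the matrix $Y^{(s)}-\cP_s$ is invertible if and only if $\mathsf d=0$.

\begin{prop}\label{corank}
Almost surely, $\mathsf d=0$.
\end{prop}

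\begin{proof}
Let $\mathsf d_{kl}$ be the corresponding dimension after exchanging the labels $\hat k$ and $\hat l$. By \eqref{inv}, it has the same law as $\mathsf d$, and the law of $(\mathsf d,\mathsf d_{kl})$ does not depend on $k\neq l$. It is the dimension of the space of primal solutions with no jumps outside $\{k,l\}$ and with
\begin{equation}\label{switch}
\partial v(k)=-\partial v(l),\qquad v(k)=v(l).
\end{equation}

Suppose that $\mathsf d\ge1$ and $\cG_s$ holds, and let $k,l>s$. Choose nonzero primal and dual solutions $v_0,u_0$ without jumps, as functions of $W_s$. Almost surely, $v_0(k)\ne v_0(l)$ and $u_0(k)\ne u_0(l)$. If $v$ satisfies \eqref{switch}, then \eqref{green} with $u=u_0$ forces $\partial v=0$. Since $v_0$ violates \eqref{switch}, we get $\mathsf d_{kl}<\mathsf d$. Letting $s\to\infty$ shows that $\mathsf d_{12}<\mathsf d$ almost surely on $\{\mathsf d\ge1\}$.

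Suppose that $\mathsf d=0$. For each $l$ there are then unique solutions $v_l,u_l$ with a unit jump at $l$ and no other jumps. By \eqref{green}, $u_l(k)=-v_k(l)$. The event $\mathcal B_{kl}:=\{\mathsf d=0,\ \mathsf d_{kl}\ge1\}$ requires that $v_k-v_l$ satisfy \eqref{switch}. That is,
\[
v_l(k)-u_l(k)=v_k(k)+v_l(l).
\]
On $\mathcal B_{k1}\cap\mathcal B_{k2}$, subtracting the two equations gives
\[
(v_1-v_2)(k)-(u_1-u_2)(k)=v_1(1)-v_2(2).
\]
On $\cG_s$, the nonzero solution $v_1-v_2$, the solution $u_1-u_2$ and the right side are all determined by $W_s$. So for $k>s$ the last equation has probability zero on $\cG_s$. Since $\P(\mathcal B_{k1}\cap\mathcal B_{k2})$ does not depend on $k\ge3$, it vanishes. For fixed $k$, the events $(\mathcal B_{kl})_{l\ne k}$ form an infinite exchangeable sequence. Hence $\P(\mathcal B_{k1})^2\le\P(\mathcal B_{k1}\cap\mathcal B_{k2})=0$.

We have shown that $\mathsf d_{12}\le\mathsf d$ almost surely, with strict inequality on $\{\mathsf d\ge1\}$. The two variables are finite and have the same law. Hence $\mathsf d=0$.
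\end{proof}

\subsection{Proof of Theorems \ref{det} and \ref{lsv}}

We return to finite $N$. The sequence $w_N$ and the subsequence in Section \ref{s.gauss} were arbitrary. So Proposition \ref{corank} and the portmanteau theorem give, for each $s\ge s_0$,
\begin{equation}\label{tight}
\lim_{\delta\to0}\limsup_{N\to\infty}\sup_{w\in\cA^\tau}\P\big(\cG_s,\ s_{\min}(Y^{(s)}-\cP_s)\le\delta\big)=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{det}]
On $\cG_s$, Schur's determinant formula gives
\[
|\det(Y^{(N)}-\cP)|=|\det(Y^{(s)}-\cP_s)|\prod_{t>s}Z_t .
\]
By \eqref{tight}, the logarithm of the first factor is tight on $\cG_s$. Apply Proposition \ref{flow} and Lemma \ref{herm}, letting first $N\to\infty$ and then $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lsv}]
Let $\cE_t$ be the $2N\times2t$ matrix whose rows are the coordinate rows at time $N$, transported to time $t$. On $\cG_s$, repeated block inversion gives
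\[
(\cP-Y^{(N)})^{-1}=\sum_{t>s}\cE_tK_t\cE_t^*+\cE_s(\cP_s-Y^{(s)})^{-1}\cE_s^* .
\]
For the stopped process, Lemma \ref{transport} gives $\E\|\cE_t\|_2^4\le CN^2$ and $\E\sum_tt^{-2}\|\cE_tE\|_2^2\le CN$. By \eqref{EK} and \eqref{Kerr},
\[
\|\E_t\cE_tK_t\cE_t^*\|_2\le t^{-2}\|\cE_tE\|_2^2+Ct^{-8/5}\|\cE_t\|_2^2,\qquad\E_t\|\cE_tK_t\cE_t^*\|_2^2\le Ct^{-5/3}\|\cE_t\|_2^4 .
\]
Split the sum over $t$ into its drift and its martingale part. These bounds show that its expected Hilbert--Schmidt norm on $\cG_s$ is at most $CN$. Together with \eqref{tight}, this shows that $N^{-1}\|(Y^{(N)}-\cP)^{-1}\|$ is tight on $\cG_s$. Lemma \ref{herm} and Proposition \ref{flow} complete the proof.
\end{proof}

\end{document}
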